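# The homomorphism problem for ℓ¹ group algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe all bounded homomorphisms $L^1(G)\to\ell^1(H)$, for every locally compact group $G$ and every discrete group $H$. This solves the homomorphism problem of abstract harmonic analysis for discrete targets. We deduce that ICC groups and torsion-free nilpotent groups are determined by their $\ell^1$-algebras, with no restriction on the norm of the isomorphism. We also construct two non-isomorphic, finitely generated, torsion-free, virtually nilpotent groups with isomorphic $\ell^1$-algebras and isomorphic group C\*-algebras.

## 1. Introduction

### Known results

The *homomorphism problem* asks for a description of all bounded homomorphisms $L^1(G)\to M(H)$. Following Beurling and Helson [1], Cohen [2] solved it for abelian groups in 1960. For general groups, Greenleaf [5] described the contractive homomorphisms, and Stokke [16] gave a Cohen-type factorization of them. Kroeker, Stephens, Stokke and Yee [10] described the positive ones, and record that the general problem is open. See also [15].

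Wendel [17] proved that an isometric isomorphism of group algebras forces the groups to be isomorphic. Kalton and Wood [9] extended this to isomorphisms of norm below about $1.246$.

A group is *C\*-superrigid* if its reduced C\*-algebra determines it. Eckhardt and Raum [4] proved that finitely generated torsion-free 2-step nilpotent groups are C\*-superrigid. Curda, Hua and Slutsky [3] recently found the first torsion-free groups that are not. Their examples arise as infinite free products, such as $F_\infty$.

### New results

Let $G$ be locally compact and $H$ discrete. We identify $h\in H$ with $\delta_h$. A *virtual graph* is an open subgroup $\Lambda\le G\times H$ such that its projection $G_\Lambda$ has finite index in $G$ and $N_\Lambda=\{h:(1,h)\in\Lambda\}$ is finite.

Take a continuous representation $\rho:\Lambda\to U(d)$ and representatives $g_1=1,\dots,g_m$ of $G/G_\Lambda$. Define a block matrix by
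$$\sigma(g)_{ab}=\frac1{|N_\Lambda|}\sum_{h:\ (g_a^{-1}gg_b,\,h)\in\Lambda}\rho(g_a^{-1}gg_b,h)\,h\ \in M_d(\mathbb CH).\tag{1}$$
Then $\sigma$ is continuous, multiplicative and bounded in $\ell^1$-norm. A finite direct sum of such maps is called *standard*.

**Theorem A.** *The bounded homomorphisms $\varphi:L^1(G)\to\ell^1(H)$ are exactly the maps*
$$\varphi(f)=\int_G f(g)\,R\,\sigma(g)\,S\,dg,$$
*where $\sigma:G\to M_n(\mathbb CH)$ is standard, $R$ is a row and $S$ a column over $\ell^1(H)$, $RSR=R$, and the idempotent $SR$ commutes with $\sigma(G)$.*

Thus every bounded homomorphism is a direct summand of a standard one. Arbitrary idempotents must appear in any answer, since for $G=1$ a homomorphism is just an idempotent. Non-discrete targets are not treated here.

Let $\Delta(G)$ be the subgroup of elements with finite conjugacy class. A group is ICC if $\Delta(G)=1$.

**Theorem B.** *Let $G,H$ be discrete, and let $\theta:\ell^1(G)\to\ell^1(H)$ be a Banach algebra isomorphism of any norm.*

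(a) *Some finite-index subgroups of $G$ and $H$ are isomorphic modulo finite normal subgroups.*

(b) *If $\Delta(G)$ is central and torsion-free, then $G\cong H$.*

(c) *If $G$ is ICC, then $\theta(g)=\chi(g)\,u\,\alpha(g)\,u^{-1}$ for a character $\chi$, an isomorphism $\alpha:G\to H$ and an invertible $u\in\ell^1(H)$.*

Part (b) covers all groups with unique roots, including torsion-free nilpotent and bi-orderable groups. Indeed, if $x\in\Delta(G)$ and $g\in G$, then $(xgx^{-1})^n=g^n$ for some $n\ge1$. Torsion-freeness alone is not enough.

**Theorem C.** *There are non-isomorphic, finitely generated, torsion-free, virtually 2-step nilpotent groups $G,H$ whose $\ell^1$-algebras are isomorphic as Banach $\ast$-algebras. Consequently $C_r^*(G)\cong C_r^*(H)$.*

To my knowledge, these are the first finitely generated, and the first amenable, torsion-free groups that are not C\*-superrigid.

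### Method

Our starting point is the treatment of derivations of free semigroup algebras by Huang, Ma and Wei [7]. They adapt the averaging method of von Neumann algebra cohomology, taking a weak limit of $L_w^{*(k-1)}D(L_w^k)$ that stays inside the algebra. They then play the uniform norm bound against the disjointness of translates.

We use both steps for homomorphisms. Averaging produces an invariant measure, and the norm bound limits the number of disjoint translates of a ball (Proposition 3). A second average produces $S$. Weak limits of translates also underlie Host's proof of the idempotent theorem [6]. Theorem B(c) is related in spirit to the height criterion of Ioana, Popa and Vaes [8].

## 2. Preliminaries

Write $\|\cdot\|$ for the $\ell^1$-norm, and put $\langle v,w\rangle=\sum_hv(h)w(h)$. We use the following standard facts.

**(F1)** On bounded subsets of $\ell^1(H)$, the weak\* topology is pointwise convergence. Convolution is separately weak\* continuous. Pointwise convergence together with convergence of norms implies norm convergence.

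**(F2)** As $h$ leaves finite sets, $\langle vh,w\rangle\to0$ and $\|vh-w\|\to\|v\|+\|w\|$, uniformly for $v,w$ in norm-compact sets. The same holds for left translates.

**(F3)** The weakly almost periodic functions on an abstract group $G$ form a closed subspace $\mathrm{WAP}(G)\subset\ell^\infty(G)$ with an invariant mean $m$ (Ryll-Nardzewski). This space contains the coefficients of every uniformly bounded multiplicative map from $G$ to the operators on a Hilbert space.

**(F4)** A connected non-compact locally compact group has a closed subgroup isomorphic to $\mathbb R$ [11, §4.13]. A locally compact group with compact identity component has a compact open subgroup (van Dantzig).

**Lemma 1.** *Let $\pi_1,\dots,\pi_k:G\to\ell^1(H)$ be bounded multiplicative maps, $k\ge1$, and let $x_1,\dots,x_k\in H$. Then $g\mapsto\sum_h\prod_j\pi_j(g)(x_jh)$ is in $\mathrm{WAP}(G)$.*

*Proof.* The algebra $\ell^1(H^k)$ acts contractively on $\ell^2(H^k/\operatorname{diag}H)$. The function is a coefficient of $\pi_1\otimes\dots\otimes\pi_k$ on this space. ∎

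**Lemma 2.** *Let $t\mapsto u_t$ be a bounded norm-continuous map $\mathbb R\to\ell^1(H)$ with $u_{s+t}=u_su_t$ and $u_0\ne0$. Then there are $q\neq0$ and $\lambda\in\mathbb R$ with $u_tq=e^{i\lambda t}q$ for all $t$.*

*Proof.* Let $M=\sup\|u_t\|$. In the unital Banach algebra $u_0\ell^1(H)u_0$ we have $u_t=\exp(ita)$, where $a$ has real spectrum. Multiplying $u_t$ by a character, we may assume $\min\operatorname{sp}(a)=0$.

Put $u_z=\exp(iza)$. All the $u_z$ are supported on one countable set. The spectral radius formula gives $1\le\|u_{iy}\|\le C_\varepsilon e^{\varepsilon y}$ for $y\geq0$ and $\varepsilon>0$. By Phragmén–Lindelöf, $\|u_z\|\le M$ on the upper half-plane.

Fix $Y>0$. The functions $f_h(z)=Yu_z(h)/(z+iY)^2$ belong to the Hardy space $H^1$ of the half-plane, and $\sum_h\int_{\mathbb R}|f_h|\le4M$. The Hardy–Littlewood maximal theorem gives an absolute constant $C$ with
$$\sum_h\int_{\mathbb R}\sup_{y>0}|f_h(x+iy)|\,dx\le4CM .$$
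For $|x|\le Y$ and $0<y\le Y$ we have $|u_{x+iy}(h)|\le5Y|f_h(x+iy)|$. So for some $x\in[-Y,Y]$, the pointwise supremum $\sup_{0<y\le Y}|u_{x+iy}|$ has norm at most $10CM$. Since $|u_{iy}|\le|u_{-x}|*|u_{x+iy}|$, we get
$$\Big\|\sup_{0<y\le Y}|u_{iy}|\Big\|\le10CM^2 .$$

Letting $Y\to\infty$ shows that a single $\ell^1$ function dominates all $u_{iy}$. Hence $u_{iy}$ has a norm cluster point $q$ as $y\to\infty$, and $\|q\|\ge1$. Cauchy's estimate gives $\|u_tu_{iy}-u_{iy}\|\le M|t|/y$. Therefore $u_tq=q$. ∎

## 3. Proof of Theorem A

The stated maps are homomorphisms, because
$$R\sigma(g)SR\sigma(g')S=RSR\sigma(gg')S=R\sigma(gg')S.$$
Conversely, let $\varphi\ne0$ be a bounded homomorphism.

### 3.1. Setup

Let $(e_i)$ be a bounded two-sided approximate identity of $L^1(G)$. Define $\pi(g)$ as the weak\* limit of $\varphi(\delta_g*e_i)$ along a fixed cofinal ultrafilter, and put $p=\pi(1)$. By (F1), $\pi(g)\varphi(f)=\varphi(\delta_g*f)$ and $\varphi(f)p=\varphi(f)$. It follows that $\pi$ is multiplicative. Put $M=\sup\|\pi(g)\|<\infty$.

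Consider the $\xi\in\ell^2(H)$ for which $g\mapsto\pi(g)\xi$ is continuous and $\varphi(f)\xi=\int f(g)\pi(g)\xi\,dg$ for all $f$. They form a closed subspace. It contains every $\varphi(e_i)$, hence also their weak limit $p$. So $\pi$ is pointwise continuous and $\varphi(f)=\int f\pi$.

The lower semicontinuous function $\|\pi(g)\|$ has a point of continuity, by Baire's theorem. By (F1), $\pi$ is norm continuous at that point, and hence everywhere.

Put $\pi'(g)(h)=\pi(g^{-1})(h^{-1})$. This is another bounded multiplicative map. Let
$$E=p\,\ell^1(H),\qquad E'=\pi'(1)\,\ell^1(H),\qquad\Gamma=G\times H .$$
The group $\Gamma$ acts continuously on $E$ by $(g,h)\xi=\pi(g)\xi h^{-1}$, and similarly on $E'$. We write $g\cdot\xi$ and $h\cdot\xi$ for the actions of the two factors. The pairing of $E$ with $E'$ is invariant, and $E'$ separates the points of $E$.

On $E\oplus E'$, the invariant norm $\|z\|_\Gamma=\sup_\gamma\|\gamma z\|$ satisfies $\|z\|\le\|z\|_\Gamma\le M\|z\|$.

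We will use the following observation twice.

**(G)** *If $X\subset E$ has dense linear span, then $p=\sum_{j=1}^n\xi_ja_j$ for some $\xi_j\in X$ and $a_j\in\ell^1(H)$.*

Indeed, choose $v$ in the span with $\|p-v\|<1$. Then $p=v(1-p+v)^{-1}$.

### 3.2. Almost periodic vectors

For any map $s:G\to H$, let $E_s$ be the closed subspace of those $\xi\in E$ for which $\{(g,s(g))\xi:g\in G\}$ is relatively norm compact. Define $E'_s$ in the same way.

**Proposition 3.** *The spaces $E_s$ span a dense subspace of $E$. The same holds for $E'$.*

*Proof.* By symmetry it suffices to treat $E$.

*Step 1: an invariant measure.* Let $z_0=(p,\pi'(1))$, and let $Z$ be the weak\* closure of $\Gamma z_0$. Then $Z^\circ=Z\setminus\{0\}$ is locally compact. Write its points as $z=(v,w)$. For a function $f$ on $Z^\circ$, put
$$\Sigma f(g)=\sum_{h\in H}f((g,h)z_0).$$

Suppose $f\in C_c(Z^\circ)$. Then $f=qf_1$, where $q$ is a finite sum of squared moduli of coordinate functions and $f_1\in C(Z)$. Approximate $f_1$ uniformly by polynomials in the coordinates and their conjugates. Since $\Sigma q$ is bounded, Lemma 1, applied to $\pi,\pi'$ and their complex conjugates, gives $\Sigma f\in\mathrm{WAP}(G)$.

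Thus $\int f\,d\mu=m(\Sigma f)$ defines a $\Gamma$-invariant Radon measure $\mu$ on $Z^\circ$. Testing on $(|v(x)|-\varepsilon)_+$ and $(|w(x)|-\varepsilon)_+$ gives
$$\int|v(x)|\,d\mu\le M,\qquad\int|w(x)|\,d\mu\le M\qquad(x\in H).\tag{2}$$

For $f=v(x)w(1)$ we have $\Sigma f(g)=(\pi(g)\pi(g^{-1}))(x)=p(x)$. The function $(1-\varepsilon/|v(x)|)_+f$ lies in $C_c(Z^\circ)$ and differs from $f$ by at most $\varepsilon|w(1)|$. This replacement changes both $\Sigma f$ and $\int f\,d\mu$ by at most $\varepsilon M$. Hence
$$p(x)=\int v(x)\,w(1)\,d\mu(v,w).\tag{3}$$

Fix $\varepsilon>0$. By Lusin's theorem there is a compact $C\subset Z^\circ$ on which the norm is continuous, with $\int_{Z^\circ\setminus C}|w(1)|\,d\mu<\varepsilon$. Replace $C$ by the support of $\mu|_C$. By (F1), the norm and weak\* topologies agree on $C$.

By (3), $p$ is within $M\varepsilon$ of $\int_Cv\,w(1)\,d\mu$, which is a norm limit of Riemann sums. The closed span of the $E_s$ is $H$-invariant. So it suffices to find, for each $z\in C$, a map $s$ such that $\{(g,s(g))z\}$ is totally bounded.

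*Step 2: packing translates.* Let $z\in C$ and $r_0=\|z\|/8$. By (F2), the set
$$F=\{h\in H:\|h\cdot z-z\|_\Gamma\le8r_0\}$$
is finite. For $0<r\le r_0$, the set $C_r=\{z'\in C:\|z'-z\|_\Gamma\le r\}$ has positive measure.

Suppose $g_1,\dots,g_n\in G$ satisfy $\|(g_i,h)z-g_j\cdot z\|_\Gamma>2r$ for all $h$ and all $i\ne j$. Then no point lies in more than $|F|$ of the sets $(g_i,h)C_r$. Put $\phi(v,w)=|v(1)|+|w(1)|$, so that $\sum_h\phi(h\cdot z')=\|z'\|$. By (2) and invariance,
$$2M|F|\ge\sum_{i,h}\int_{(g_i,h)C_r}\phi\,d\mu=\sum_i\int_{C_r}\|g_i\cdot z'\|\,d\mu(z')\ge n\,\mu(C_r)\frac{\|z\|}{2M}.$$
Only countably many $h$ contribute here, because $C_r$ is norm compact.

So $n$ is bounded. A maximal family gives a finite set $G_r\subset G$ such that every point of $\Gamma z$ is within $2r$ of a point of $(G_r\times H)z$.

Choose $s(g)$ so that $(g,s(g))z$ is within $2r_0$ of the finite set $G_{r_0}\cdot z$. Fix $y\in G_{r_0}\cdot z$. A point of $\Gamma z$ within $2r_0$ of $y$ is within $2r$ of some $(g',h)z$ with $g'\in G_r$ and $\|(g',h)z-y\|_\Gamma\le4r_0$. For each $g'$ there are at most $|F|$ such $h$. Since $r$ is arbitrary, $\{(g,s(g))z\}$ is totally bounded. ∎

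### 3.3. A direct sum decomposition

Call $s$ and $s'$ *equivalent* if $\{s'(g)s(g)^{-1}:g\in G\}$ is finite. The spaces $E_s,E'_s$ depend only on the class $c=[s]$, so we write $E_c,E'_c$. The formula $((g_0,h_0)s)(g)=s(gg_0)h_0^{-1}$ defines an action of $\Gamma$ on classes, and $\gamma E_c=E_{\gamma c}$. Let $\mathcal C=\{c:E_c\ne0\}$.

**Proposition 4.** *There is a constant $C_0$ such that every $\xi\in E$ has a unique absolutely convergent expansion $\xi=\sum_c\xi_c$ with $\xi_c\in E_c$, and $\sum_c\|\xi_c\|\le C_0\|\xi\|$. The set $\mathcal C$ consists of finitely many $H$-orbits.*

*Proof.* By Proposition 3 and (G), $p=\sum_{j\le n}\xi_ja_j$ with $\xi_j\in E_{c_j}$. Then
$$\xi=p\xi=\sum_{j,h}(a_j\xi)(h)\,\xi_jh.$$
This gives an expansion with the required bound, using only the $H$-orbits of $c_1,\dots,c_n$.

Next let $\xi\in E_s$ and $\eta\in E'_{s'}$. The vectors $\xi_g=(g,s(g))\xi$ and $\eta_g=(g,s'(g))\eta$ range over relatively compact sets, and
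$$\langle\xi,\eta\rangle=\langle\xi_g\,s(g)s'(g)^{-1},\eta_g\rangle .$$
By (F2), this vanishes unless $s$ and $s'$ are equivalent.

If $\sum_c\xi_c=0$, it follows that each $\xi_c$ annihilates every $E'_{c'}$. By Proposition 3, $\xi_c=0$. This proves uniqueness, and therefore also the assertion about orbits. ∎

Fix $c\in\mathcal C$. Let $\Gamma_c$ be its stabilizer and $H_c=\Gamma_c\cap H$. Let $\mathcal R_c$ be the algebra of bounded operators on $E_c$ that commute with $H_c$.

Extend $T\in\mathcal R_c$ to an operator $\tilde T$ on $E$, equal to $hTh^{-1}$ on $E_{hc}$ and to zero on the remaining summands. Then $\tilde T$ is bounded and commutes with $H$. So it is left multiplication by $\iota(T):=\tilde Tp$.

The map $\iota:\mathcal R_c\to\ell^1(H)$ is a bounded injective homomorphism. On bounded sets it is continuous from the strong operator topology to the norm topology, because the expansion of $p$ converges absolutely.

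### 3.4. The virtual graph

Let $L$ be the closure of the image of $\Gamma_c$ in the group of surjective linear isometries of $(E_c,\|\cdot\|_\Gamma)$, with the strong operator topology.

**Proposition 5.** *The group $L$ has a compact open subgroup $K_c$. Its preimage $\Lambda_c\le\Gamma_c$ is a virtual graph.*

*Proof.* Write $c=[s]$. For $0\ne\xi\in E_c$, consider the symmetric open set
$$U_\xi=\{l\in L:\|l\xi-\xi\|_\Gamma<\|\xi\|/2\}.$$
If $(g,h)\in\Gamma_c$ maps into $U_\xi$, then (F2) confines $hs(g)^{-1}$ to a fixed finite set. Such elements are dense in $U_\xi$, so $U_\xi\zeta$ is relatively compact for every $\zeta\in E_c$.

By Tychonoff's theorem, every net in $U_\xi$ has a subnet that converges strongly together with its inverses. So $U_\xi$ is relatively compact. Thus $L$ is locally compact, and non-zero vectors have compact stabilizers.

By (F2), the image of $H_c$ meets $U_\xi$ in a finite set. This image is therefore discrete, hence closed, hence normal in $L$. So the identity component $L^0$ centralizes it, that is, $L^0\subset\mathcal R_c$.

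Let $(l_t)$ be a one-parameter subgroup of $L^0$. Lemma 2, applied to $u_t=\iota(l_t)$, gives an eigenvector $q=u_0q$ in the sum of the spaces $E_{hc}$. Translating a non-zero component of $q$ gives $0\ne\xi\in E_c$ with $l_t\xi=e^{i\lambda t}\xi$. A cocompact subgroup of $\mathbb R$ then fixes $\xi$, so $\{l_t\}$ is relatively compact. By (F4), $L^0$ is compact and $L$ has a compact open subgroup $K_c$.

By (F2), $\Lambda_c\cap H$ is finite. Choose non-zero $\xi_1,\dots,\xi_n\in E_c$ and $0<\varepsilon<\|\xi_1\|/C_0$ such that $K_c$ contains every element of $L$ that moves each $\xi_j$ by less than $\varepsilon$.

Any $\gamma\in\Gamma$ that moves each $\xi_j$ by less than $\varepsilon$ must fix $c$. Otherwise $\xi_1$ would be the $c$-component of $\xi_1-\gamma\xi_1$, contradicting Proposition 4. Hence every such $\gamma$ lies in $\Lambda_c$. In particular $\Lambda_c$ is open.

Finally, partition $G$ into finitely many sets on each of which all the vectors $(g,s(g))\xi_j$ vary by less than $\varepsilon$. If $g,g'$ lie in the same set, then $(g,s(g))^{-1}(g',s(g'))\in\Lambda_c$. So $G_{\Lambda_c}$ has finite index. ∎

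### 3.5. End of the proof

Let $\mathcal C_0$ be a set of representatives for the $H$-orbits in $\mathcal C$. By the Peter–Weyl theorem, the finite-dimensional $K_c$-invariant subspaces span a dense subspace of $E_c$. By (G), finitely many such subspaces $W\subset E_c$, with $c\in\mathcal C_0$, generate $E$ as a right $\ell^1(H)$-module.

For each of them choose a basis, written as a row $\xi$, such that
$$\pi(g)\xi h^{-1}=\xi\rho(g,h)\qquad((g,h)\in\Lambda_c),$$
where $\rho$ is a continuous unitary representation. Multiply on the right by $h$ and average over the possible $h$. This shows that the row $R_W=(\pi(g_1)\xi,\dots,\pi(g_m)\xi)$ satisfies $\pi(g)R_W=R_W\sigma_W(g)$, with the coset representatives $g_a$ and the map $\sigma_W$ as in (1).

Concatenating these rows gives a standard $\sigma$, a row $R$ and a column $S_0$ with
$$\pi(g)R=R\sigma(g),\qquad pR=R,\qquad RS_0=p .$$

The family $\sigma(g)S_0\pi(g^{-1})$ is bounded in $\ell^1(H)^n$. Its coordinates are in $\mathrm{WAP}(G)$, by (F3) applied on $\ell^2(H)^n$. So we can form the weak\* mean
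$$S=m_g\big[\sigma(g)S_0\pi(g^{-1})\big]\in\ell^1(H)^n .$$
By (F1) and invariance of $m$, we have $RS=p$ and $\sigma(g)S=S\pi(g)$. Therefore $\pi(g)=R\sigma(g)S$, $RSR=R$, and $SR$ commutes with $\sigma(G)$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Apply Section 3 to $\pi=\theta|_G$, so that $E=\ell^1(H)$. Write $H_\Lambda$ for the projection of $\Lambda$ to $H$. We use three classical results. The first two are due to B. H. Neumann (see [12, Chapter 4]).

- A group is not a finite union of cosets of subgroups of infinite index.
- If $H$ has no non-trivial finite normal subgroup, then $\Delta(H)$ is torsion-free abelian.
- If $A$ is torsion-free abelian, every invertible $f\in\ell^1(A)$ with $\sup_{n\in\mathbb Z}\|f^n\|<\infty$ is a unimodular multiple of a group element (Beurling–Helson and Cohen; see [14, §4.7]).

For such $A$ the dual group is connected, so the only idempotents of $\ell^1(A)$ are $0$ and $1$.

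**(a)** For $0\ne\xi\in E_c$, the translates of $\theta^{-1}(\xi)$ by $\Lambda_c\cap G$ form a relatively compact set. So $\Lambda_c\cap G$ is finite, by (F2).

Extend $\sigma$ linearly to $\ell^1(G)$. Choose finitely supported $R',S'$ so close to $R,S$ that
$$\|h-R'\sigma(\theta^{-1}(h))S'\|<1\quad\text{for all }h\in H.$$
Then $H$ is covered by finitely many sets $xH_{\Lambda_c}y$ with $c\in\mathcal C_0$. So $H_\Lambda$ has finite index for some $\Lambda=\Lambda_c$ with $c\in\mathcal C_0$. Goursat's lemma gives $G_\Lambda/(\Lambda\cap G)\cong H_\Lambda/(\Lambda\cap H)$.

**(b)** Keep this $c$ and $\Lambda$. We use the following observation in both $G$ and $H$.

(∗) *If $f\in\ell^1(G)$ has a relatively compact orbit under conjugation by a finite-index subgroup, then $f$ is supported on $\Delta(G)$.*

This holds because there are only finitely many points at which some member of a given compact subset of $\ell^1(G)$ has modulus at least $\varepsilon$.

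Let $A=\Delta(G)$. The centre of $\ell^1(G)$ is $\ell^1(A)$, which has no non-trivial idempotents. So neither $G$ nor $H$ has a non-trivial finite normal subgroup, and $B=\Delta(H)$ is torsion-free abelian.

*Step 1: $\Gamma_c$ projects onto both $G$ and $H$.* For each $H$-orbit in $\mathcal C$, the projection onto the corresponding summands is left multiplication by an idempotent $\theta(q)$. Conjugation by $G$ permutes these finitely many $q$. By (∗) they lie in $\ell^1(A)$, so there is only one orbit: $\mathcal C=Hc$.

The projection onto the summands indexed by $Gc$ commutes with $\theta(G)$. So it is right multiplication by a non-zero idempotent. This idempotent commutes with $H_\Lambda$, since $H_\Lambda$ preserves $Gc$. By (∗) it lies in $\ell^1(B)$, so it equals $1$. Thus $Gc=Hc$, which proves the claim.

*Step 2: $H_c=B$.* For $g\in G_\Lambda$ choose $s(g)$ with $(g,s(g))\in\Lambda$, and put $s(g_ag)=s(g)$. Then $E_c\subset E_s$, so $c=[s]$. Hence $h$ fixes $c$ exactly when $\{s(g)h^{-1}s(g)^{-1}\}$ is finite. Since $H_\Lambda=N_\Lambda s(G)$ has finite index, this means $h\in B$.

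*Step 3: $j=\theta^{-1}\iota$ maps $\mathcal R_c$ isomorphically onto $\ell^1(A)$.* For $T\in\mathcal R_c$ and $\gamma=(g,h)\in\Gamma_c$,
$$j(\gamma T\gamma^{-1})=g\,j(T)\,g^{-1}.\tag{4}$$
Indeed, the corresponding operators on $E$ commute with $H$ and agree on $E_c$. Compactness of $K_c$, continuity of $\iota$ and (∗) give $j(T)\in\ell^1(A)$.

Conversely, if $f\in\ell^1(A)$, then $\theta(f)$ is central and lies in $\ell^1(B)$. So it preserves $E_c$, and $j(\theta(f)|_{E_c})=f$.

*Step 4: the isomorphism.* By (4), $\Gamma_c$ commutes with $\mathcal R_c$. Since $B$ is abelian, it acts by elements of $\mathcal R_c$. Hence $\Gamma_c$ also acts by elements of $\mathcal R_c$. The Beurling–Helson–Cohen theorem now gives homomorphisms $\chi:\Gamma_c\to\mathbb T$ and $d:\Gamma_c\to A$ with $j(\gamma)=\chi(\gamma)d(\gamma)$.

By Step 3, $A\subset\Gamma_c$ and $d$ is the identity on $A$. Also, each $a\in A$ acts on $E_c$ as an absolutely convergent combination of elements of $B$. Applying $j$ shows that $d(B)=A$.

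So $\Lambda_0=\ker d$ satisfies $\Gamma_c=\Lambda_0A=\Lambda_0B$, and it projects onto both $G$ and $H$. It acts on $E_c$ by scalars, so $\Lambda_0\cap G$ and $\Lambda_0\cap H$ are finite by (F2). They are normal in $G$ and $H$ respectively, hence trivial. Thus $\Lambda_0$ is the graph of an isomorphism $\alpha:G\to H$.

**(c)** Now $A=B=1$, so the algebra of all bounded operators on $E_c$ is one-dimensional. Thus $E_c=\mathbb Cu$. By Proposition 4, $\xi\mapsto u\xi$ is a bijection of $\ell^1(H)$, so $u$ is invertible. Finally, $\theta(g)u\alpha(g)^{-1}=\chi(g,\alpha(g))u$. ∎

## 5. Proof of Theorem C

The construction uses a line bundle on a 4-torus whose Chern class is invariant under a finite group. The failure of the bundle to be equivariant twists a group extension. This is the classical obstruction to an invariant theta characteristic (compare [13]). We enlarge the group until the bundle becomes trivial over the group algebra.

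Write $\mathrm e(t)=e^{2\pi it}$ and $[x,y]=xyx^{-1}y^{-1}$.

### 5.1. A central element that is a product of exponentials

Let $N_0$ be the Heisenberg group with generators $a_i,a_i'$ $(i\in\mathbb Z/3)$ and a central generator $z$, subject to
$$[a_i,a_j']=z^{\delta_{ij}},\qquad[a_i,a_j]=[a'_i,a'_j]=1.$$
Let $N=N_0\rtimes\mathbb Z$, where the generator $\tau$ of $\mathbb Z$ raises all indices by one. Then $z$ and $\tau^3$ are central, $N/\langle z\rangle$ is torsion-free, and $N_{\rm ab}\cong\mathbb Z^3$.

**Lemma 6.** *In $\ell^1(N)$, the element $z$ is a finite product of elements $\exp(ih)$ with $h=h^*$.*

*Proof.* Such products form a normal subgroup $\mathcal U$ of the unitary group. Put $\tau'=a_1\tau a_1^{-1}$, so that $\tau'^3=\tau^3$.

Choose closed arcs $I,I'\subset\mathbb T$ with disjoint images under cubing. Choose smooth degree-one maps $f,f':\mathbb T\to\mathbb T$ equal to $1$ outside $I$ and $I'$ respectively. Since $f(\zeta)=\zeta e^{i\phi(\zeta)}$ with $\phi$ smooth and real, $f(\tau)\equiv\tau$ modulo $\mathcal U$. Likewise $f'(\tau')\equiv\tau'$.

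Take a smooth $\psi$ equal to $1$ on the image of $I$ and to $0$ on the image of $I'$. The central element $\psi(\tau^3)$ fixes $f(\tau)-1$ and annihilates $f'(\tau')-1$. So these two elements have product zero in both orders, and $f(\tau)$ commutes with $f'(\tau')$.

Therefore $[\tau',\tau]=a_1a_2^{-2}a_3$ lies in $\mathcal U$. Hence so does $[a_1a_2^{-2}a_3,a_1']=z$. ∎

### 5.2. Two extensions of the Klein bottle group

Let $B$ be the additive group of Hurwitz quaternions. It has the basis
$$t_1=\tfrac12(1+\mathbf i+\mathbf j+\mathbf k),\quad t_2=\mathbf i,\quad s_1=\mathbf i+\mathbf j,\quad s_2=\mathbf i+\mathbf k .$$
The group $Q=\langle\mathbf i,\mathbf j\rangle$ of order 8 acts on $B$ by left multiplication. Modulo $2B$, it fixes $s_1$ and $s_2$, and
$$\mathbf it_1\equiv t_1+s_2,\quad\mathbf it_2\equiv t_2+s_1+s_2,\quad\mathbf jt_1\equiv t_1+s_1,\quad\mathbf jt_2\equiv t_2+s_2.\tag{5}$$

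The group of coinvariants $B_Q$ is killed by $2$, since $-1\in Q$. The elements $s_1=\mathbf i-(-\mathbf k)\mathbf i$ and $s_2=\mathbf i-\mathbf j\mathbf i$ vanish in $B_Q$. By (5), the coefficient of $t_2$ modulo 2 is $Q$-invariant. So $\mathbf j=s_1-t_2$ does not vanish in $B_Q$.

Let $V=\operatorname{Hom}(B,\mathbb R)$ and $T=\operatorname{Hom}(B,\mathbb Z)$. Regard elements of $B_{\mathbb R}=B\otimes\mathbb R$ as linear forms on $V$. Put
$$\beta(v,v')=t_1(v)s_1(v')+t_2(v)s_2(v'),\qquad\omega(v,v')=\beta(v,v')-\beta(v',v).$$
Then
$$2\omega=(1\wedge\mathbf i-\mathbf j\wedge\mathbf k)+(1\wedge\mathbf j+\mathbf i\wedge\mathbf k).$$
Both brackets are fixed by $\mathbf i$ and $\mathbf j$, so $\omega$ is $Q$-invariant.

The Klein bottle group $P=\langle x,y\mid x^2=y^2\rangle$ maps onto $Q$ by $x\mapsto\mathbf i$, $y\mapsto\mathbf j$. Define the subgroup
$$\tilde P=\Big\{(a,r)\in B_{\mathbb R}\rtimes P:\ a(n)\equiv\tfrac12(r\beta-\beta)(n,n)\ \ (\mathrm{mod}\ \mathbb Z)\ \text{ for all }n\in T\Big\}.$$
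By (5), modulo 2 we have $(\mathbf i\beta-\beta)(n,n)\equiv s_2(n)$ and $(\mathbf j\beta-\beta)(n,n)\equiv s_1(n)+s_2(n)$. So $\tilde P$ contains
$$\tilde x=\big(\tfrac12(\mathbf i+\mathbf k),x\big),\qquad\tilde y=\big(\tfrac12(\mathbf j+\mathbf k),y\big).$$
Thus $\tilde P$ is an extension of $P$ by $B$, with defining relation
$$\tilde x^2\tilde y^{-2}=\tfrac12(1+\mathbf i)(\mathbf i+\mathbf k)-\tfrac12(1+\mathbf j)(\mathbf j+\mathbf k)=-\mathbf j\in B .$$
Consequently
$$\tilde P_{\rm ab}=(B_Q\oplus\mathbb Z\tilde x\oplus\mathbb Z\tilde y)/\langle2\tilde x-2\tilde y+\mathbf j\rangle,$$
in which $\tilde x-\tilde y$ has order 4. In contrast, $(B\rtimes P)_{\rm ab}=B_Q\oplus\mathbb Z\oplus\mathbb Z/2$ has no element of order 4.

### 5.3. The groups

Let $\Omega=Qs_1\cup Qs_2$. For each $s\in\Omega$ take a copy $N_s$ of $N$, with central element $z_s$. Put
$$D=\Big(B\times\prod_{s\in\Omega}N_s\Big)\Big/\big\langle z_s=s:\ s\in\Omega\big\rangle .$$
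Then $B$ embeds centrally in $D$, with torsion-free quotient $(N/\langle z\rangle)^\Omega$. The group $Q$ acts on $D$ by acting on $B$ and permuting the $N_s$. Write $\alpha$ for the resulting action of $P$, and define
$$H=D\rtimes P,\qquad G=(D\rtimes\tilde P)\big/\{(b,b^{-1}):b\in B\}.$$

Both groups are extensions of $P$ by $D$, so they are finitely generated and torsion-free. In both, $B$ is centralized by a finite-index subgroup and the quotient by $B$ is virtually abelian. So both are virtually 2-step nilpotent.

Since $z\in[N,N]$ and $\Omega$ vanishes in $B_Q$,
$$G_{\rm ab}\cong\tilde P_{\rm ab}\oplus(\mathbb Z^3)^{Q\backslash\Omega},\qquad H_{\rm ab}\cong(B\rtimes P)_{\rm ab}\oplus(\mathbb Z^3)^{Q\backslash\Omega}.$$
Only the first has an element of order 4. Hence $G\not\cong H$.

### 5.4. The isomorphism

Let $\mathcal A=\ell^1(D)$. For $v\in V$, let $\mathcal A_v$ be its quotient by the closed $\ast$-ideal generated by the elements $\delta_b-\mathrm e(b(v))$, $b\in B$. Then $\mathcal A_{v+n}=\mathcal A_v$ for $n\in T$. These quotients separate the points of $\mathcal A$, by uniqueness of Fourier series on each coset of $B$.

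Let $\mathcal F$ be the $\ast$-algebra of fields $v\mapsto f(v)\in\mathcal A_v$ that agree locally on $V$ with elements of $\mathcal A$. A smooth $T$-periodic scalar function is an element of $\ell^1(B)$. So $\mathcal F$ contains $C^\infty(V)$. A finite smooth partition of unity on $V/T$ identifies $\mathcal A$ with the $T$-periodic fields in $\mathcal F$. The action $\alpha$ extends to $\mathcal F$ by $(\alpha_rf)(v)=\alpha_r(f(r^{-1}v))$.

By Lemma 6, for $k=1,2$ we can write $\delta_{s_k}=\prod_l\exp(ih_{kl})$ with $h_{kl}\in\mathcal A$ self-adjoint. Choose a smooth real function $\phi$ on $[0,1]$ that is $0$ near $0$ and $1$ near $1$. When $m\le t_k(v)<m+1$ with $m\in\mathbb Z$, let $u_k(v)$ be the image in $\mathcal A_v$ of
$$\delta_{s_k}^{\,m}\prod_l\exp\big(i\phi(t_k(v)-m)h_{kl}\big).$$

Near a point where $t_k(v)=m$, this expression is constantly $\delta_{s_k}^m$. Near any other point, $\phi(t_k(v)-m)$ agrees with a smooth periodic function. So $u_k$ is a unitary element of $\mathcal F$. It satisfies $u_k(v+n)=\mathrm e(t_k(n)s_k(v))u_k(v)$.

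Put $u(v)=\mathrm e(-\tfrac12\beta(v,v))\,u_1(v)u_2(v)$. Then
$$u(v+n)=\mathrm e\big(\tfrac12\omega(n,v)-\tfrac12\beta(n,n)\big)u(v)\qquad(n\in T).\tag{6}$$
Since the factor is scalar, $\Phi(f)=u^*fu$ defines a $\ast$-automorphism of $\mathcal A$. It is bounded by the closed graph theorem.

For $(a,r)\in\tilde P$, define the unitary field
$$w_{a,r}=\mathrm e(a(\cdot))\,u^*\alpha_r(u).$$
By (6) and the invariance of $\omega$, translation by $n\in T$ multiplies this field by $\mathrm e\big(a(n)-\tfrac12(r\beta-\beta)(n,n)\big)=1$. Hence $w_{a,r}\in\mathcal A$. Directly from the definition,
$$w_{a,r}\,\alpha_r(w_{a',r'})=w_{a+ra',\,rr'},\qquad w_{a,r}\,\alpha_r(\Phi(f))\,w_{a,r}^*=\Phi(\alpha_r(f)),$$
and $w_{b,1}=\delta_b=\Phi(\delta_b)$ for $b\in B$. So the assignments
$$d\mapsto\Phi(\delta_d)\quad(d\in D),\qquad(a,r)\mapsto w_{a,r}\,\delta_r$$
define a homomorphism from $G$ to the unitary group of $\ell^1(H)$.

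Choose lifts $(a_r,r)\in\tilde P$ with $a_r$ depending only on the image of $r$ in $Q$. Then only finitely many different unitaries $w_{a_r,r}$ occur. The linear extension of our homomorphism is
$$\sum_{r\in P}f_r\,\delta_{(a_r,r)}\longmapsto\sum_{r\in P}\Phi(f_r)\,w_{a_r,r}\,\delta_r\qquad(f_r\in\mathcal A).$$
It is bounded with bounded inverse, so it is a $\ast$-isomorphism $\ell^1(G)\to\ell^1(H)$. It induces an isomorphism of the enveloping C\*-algebras. These are the reduced group C\*-algebras, because both groups are amenable. ∎
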